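\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,mathtools}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ep}{\mathbf E_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{A universal $q$ for first-order transitions on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that there is a universal constant $q_0$ such that, for every $q\geq q_0$ and every transitive graph of superlinear growth, the random-cluster model with cluster weight $q$ has a temperature at which an ordered and a disordered phase coexist. If the graph is amenable, this temperature is the critical one, so the $q$-state Potts model has a discontinuous phase transition. The result is degree-uniform, in the spirit of the gap at $1$ for percolation of Panagiotis \& Severo. In the proof, reflection positivity and cluster expansions are replaced by the log-supermodularity of the free and wired partition functions.
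\end{abstract}

\section{Introduction}

\textbf{Motivation and main result.} Let $G=(V,E)$ be an infinite, connected, locally finite, simple graph. Fix $q\geq1$ and $\beta>0$, and write $\Ep$ for the expectation of Bernoulli bond percolation $\omega$ with parameter $p=1-e^{-\beta}$. For a finite set $\Lambda\subset V$, let $k^0_\Lambda(\omega)$ be the number of clusters of the restriction of $\omega$ to $\Lambda$, and let $k^1_\Lambda(\omega)$ be the number of clusters of $\omega$ that are contained in $\Lambda$. Weighting percolation by $q^{k^0_\Lambda}$ or by $q^{k^1_\Lambda}$ gives the \emph{free} and \emph{wired random-cluster measures} $\phi^0_\Lambda$ and $\phi^1_\Lambda$. They converge, as $\Lambda\uparrow V$, to measures $\phi^0_\beta$ and $\phi^1_\beta$. Denoting by $\mathcal C_o$ the cluster of a fixed vertex $o$, we set
$$\theta(\beta)\coloneqq\phi^1_\beta[\,|\mathcal C_o|=\infty\,],\qquad \beta_c\coloneqq\inf\{\beta>0:\theta(\beta)>0\}.$$
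For integer $q\geq2$, the spontaneous magnetisation of the $q$-state Potts model is $(1-1/q)\theta$. The phase transition is called \emph{discontinuous} if $\theta(\beta_c)>0$.

On $\Z^d$ with $d\geq2$, the transition is discontinuous for large $q$. Koteck\'y \& Shlosman \cite{KS82} proved this by reflection positivity, and Laanait, Messager, Miracle-Sol\'e, Ruiz \& Shlosman \cite{LMMRS91} by Pirogov--Sinai theory. On $\Z^2$ it is discontinuous exactly when $q>4$ \cite{DGHMT21,DST17}, and Biskup \& Chayes \cite{BC03} obtained a first-order transition for each integer $q\geq3$ in sufficiently high dimension. On a nonamenable graph, Jonasson \cite{Jon99} showed that $\phi^0_\beta\neq\phi^1_\beta$ for an interval of $\beta$ once $q$ is large in terms of the degree and the Cheeger constant -- see also \cite{HJL02}, and \cite{HJP23} for finite expanders.

A phase transition exists on every transitive graph of superlinear growth, by the theorem of Duminil-Copin, Goswami, Raoufi, Severo \& Yadin \cite{DGRSY20}. It is natural to ask whether it is always of first order for large $q$. The methods above do not answer this. A general group has no reflections, and the nonamenable arguments need boundaries to be comparable to volumes. Pirogov--Sinai theory needs coarsely connected contours (see \cite{CHP24} for its scope beyond lattices), and this property fails already on the lamplighter group \cite{Tim07}. To our knowledge, the question was open for every value of $q$ on the lamplighter group and on groups of intermediate growth.

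For percolation, the existence of the transition is now known with uniform constants. Panagiotis \& Severo \cite{PS23} proved that $p_c\leq1-\varepsilon_0$ on all Cayley graphs of superlinear growth, and Bassil \cite{Bas26} extended this to transitive graphs. Hartarsky, Severo \& Teixeira \cite{HST26} proved that $p_c\leq C/D$ for bond percolation, where $D$ is the degree. We answer the question above with the same uniformity: the bound on $q$ depends neither on the graph nor on its degree.

\begin{theorem}\label{thm:main}
There are universal constants $q_0,c>0$ such that the following holds. For every transitive graph $G$ of degree $D$ and superlinear growth, and every real $q\geq q_0$, there is $\beta>0$ such that
\begin{equation}\label{eq:main}
\theta(\beta)\geq1-q^{-1/8}\qquad\text{and}\qquad \phi^0_\beta[\,|\mathcal C_o|\geq N\,]\leq q^{1-c\sqrt{N/D}}\quad\text{for all }N\geq1.
\end{equation}
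\end{theorem}

\begin{theorem}\label{thm:amenable}
If moreover $G$ is amenable, then \eqref{eq:main} holds at $\beta=\beta_c$. In particular, the phase transition is discontinuous. Furthermore, for a universal constant $C$,
$$\theta(\beta_c)\geq1-\frac{(\log q)^C}{q}\qquad\text{and}\qquad 2\log q-2\leq D\beta_c\leq2\log q+C\log\log q.$$
\end{theorem}

\begin{remark}
On an amenable graph, the usual convexity argument \cite[Section 4.5]{Gri06} turns $\phi^0_{\beta_c}\neq\phi^1_{\beta_c}$ into non-differentiability of the free energy at $\beta_c$. The growth assumption is necessary, since $\beta_c=\infty$ under linear growth, and the square lattice shows that $q_0>4$.
\end{remark}

We have not computed $q_0$. For nonamenable graphs we obtain \eqref{eq:main} on an open set of $\beta$, but we do not prove that $\theta$ jumps at $\beta_c$.

\quad

\textbf{About the proof.} The uniformity in the degree has a parallel in \cite{PS23}. There, a dependent model is superposed with an independent Bernoulli percolation, and a price is paid at each dyadic scale. The price grows with the degree, but it is offset by geometric estimates that improve with the degree. These come from the finitary Gromov theorem of Breuillard, Green \& Tao \cite{BGT12}, through volume growth and edge isoperimetry, and they make the sum over scales universally bounded. Here, a similar sum over scales bounds the entropy of the interfaces between order and disorder. The Gaussian free field of \cite{PS23} is not needed, because isoperimetry can be used directly, in the degree-sharp form given in \cite{HST26}.

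We first need an energy estimate. The probability that a set $A$ is a droplet of one phase in the other is at most $e^{-\beta|\partial A|/2}$ times a ratio of partition functions. Controlling this ratio is the main difficulty in Pirogov--Sinai theory. We observe that, suitably normalised, the free and the wired partition functions are \emph{both} log-supermodular functions of the domain. Together with transitivity, this produces an exhaustion of $G$ along which the ratio is under control -- see Theorem~\ref{thm:stable}. This takes the place of the chessboard estimate of \cite{KS82}. It is related to the use of Shearer's inequality for entropy on amenable groups \cite{DFR16}.

We then have to sum over droplets. The number of minimal cutsets grows at most exponentially \cite{EST25}, but a plain union bound would force $q$ to grow with $D$, because the relevant $\beta$ is only of order $(\log q)/D$. Instead, we select a droplet of minimal boundary and reconstruct it by a random contraction in the style of Karger \& Stein \cite{KS96}. When the contraction has to guess one particular edge, minimality provides an edge that is open. This has probability $O(\beta)$, which cancels the factor $D$ from the guess. Bounds of Peierls type that depend only on weighted isoperimetry were obtained for Bernoulli percolation in \cite{HST26}. Our summation is in the same spirit, and we do not claim that principle as new.

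Finally, on amenable graphs an entropy argument excludes infinite interfaces, so that $\theta$ is either $0$ or close to $1$. On nonamenable graphs, the ranges of $\beta$ in which the two phases are stable are open, and therefore overlap.

\section{Preliminaries}\label{sec:prelim}

From now on, $G$ is transitive, of degree $D$ and of superlinear growth, and we write
$$t\coloneqq\beta D.$$
The ball of radius $r$ around $x$ is denoted by $B(x,r)$. For $S\subset V$, we let $E(S)$ and $\partial S$ be the sets of edges with two endpoints and with exactly one endpoint in $S$, respectively. We identify a configuration with its set of open edges. An \emph{exhaustion} is a sequence of finite sets such that every vertex lies in all but finitely many of them. The graph is \emph{amenable} if it has a \emph{F\o lner sequence}, that is, finite sets $W_n$ with $|\partial W_n|/|W_n|\to0$. In that case, for each $r$, all but $o(|W_n|)$ vertices $x\in W_n$ satisfy $B(x,r)\subset W_n$.

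\subsection{The random-cluster model}

For $i\in\{0,1\}$, let $Z^i(\Lambda)\coloneqq\Ep[q^{k^i_\Lambda}]$. Under $\phi^0_\Lambda$ we declare the edges outside $E(\Lambda)$ closed, and under $\phi^1_\Lambda$ we declare the edges outside $E(\Lambda)\cup\partial\Lambda$ open. Let $K_\Lambda$ be the set of vertices connected to $V\setminus\Lambda$, including $V\setminus\Lambda$ itself, and let $K_\infty$ be the union of the infinite clusters. We will use the following standard facts -- see \cite[Chapters 3--5]{Gri06}, and \cite{HJL02} for general graphs.
\begin{enumerate}[(a)]
\item\label{f:mono} The measure $\phi^0_\Lambda$ is stochastically increasing in $\Lambda$, and $\phi^1_\Lambda$ is stochastically decreasing. They converge along every exhaustion to automorphism-invariant measures, and $\phi^0_\beta\leq\phi^1_\beta$.
\item\label{f:theta} The probability $\phi^1_\Lambda[o\in K_\Lambda]$ is non-increasing in $\Lambda$ and converges to $\theta(\beta)$. The function $\theta$ is non-decreasing and right-continuous.
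\item\label{f:tail} The measure $\phi^1_\beta$ is tail trivial. Hence $K_\infty\neq\emptyset$ almost surely whenever $\theta(\beta)>0$.
\end{enumerate}
Since $k^i_\Lambda$ is non-increasing in $\omega$, Harris' inequality gives, for every finite set of edges $T$,
\begin{equation}\label{eq:harris}
\Ep[q^{k^i_\Lambda}\one_{T\subset\omega}]\leq p^{|T|}Z^i(\Lambda).
\end{equation}

\begin{lemma}\label{lem:local}
Along every exhaustion, the law of $(\omega,K_\Lambda)$ under $\phi^1_\Lambda$ converges locally to the law of $(\omega,K_\infty)$ under $\phi^1_\beta$.
\end{lemma}
\begin{proof}
By \ref{f:mono}, we can couple the two configurations so that the first contains the second. Then $K_\Lambda\supset K_\infty$. By \ref{f:mono} and \ref{f:theta}, the marginals at each edge and each vertex converge. Hence each coordinate agrees with probability tending to $1$.
\end{proof}

\subsection{Growth and isoperimetry}

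The structure theory initiated in \cite{BGT12} and extended to transitive graphs by Tessera \& Tointon \cite{TT21} leads to the bound $|B(o,n)|\geq\varepsilon Dn^2$, with $\varepsilon>0$ universal. As in \cite{PS23}, a uniform growth bound translates into a uniform isoperimetric inequality. This is the only geometric input that we take from the literature.

\begin{theorem}[{\cite[Lemma 4.1]{HST26}}]\label{thm:isop}
There is a universal constant $c_1>0$ such that, in every transitive graph of degree $D$ and superlinear growth, every finite set $S$ satisfies $|\partial S|\geq c_1\sqrt{D|S|}$.
\end{theorem}

For small sets we need two more bounds. The first is a theorem of Mader \cite{Mad71}, whose short proof we recall.

\begin{lemma}\label{lem:small}
Every finite non-empty set $S$ satisfies $|\partial S|\geq D$. If $|S|\leq D/2$, then $|\partial S|\geq D|S|/2$.
\end{lemma}
\begin{proof}
The second claim holds because $G$ is simple. For the first, let $S$ minimise $|\partial S|$ among finite non-empty sets, and have least cardinality among the minimisers. Suppose that an automorphic image $S'$ of $S$ meets $S$. Since $|\partial(S\cap S')|+|\partial(S\cup S')|\leq2|\partial S|$, the set $S\cap S'$ is also a minimiser, so $S'=S$. It follows that $S$ induces a regular graph, of some degree $d\leq\min\{|S|,D\}-1$. Thus $|\partial S|\geq(d+1)(D-d)\geq D$.
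\end{proof}

In particular,
\begin{equation}\label{eq:psi}
\psi(N)\coloneqq\min\{|\partial S|:N\leq|S|<\infty\}\geq\max\{D,c_1\sqrt{DN}\}\qquad\text{for all }N\geq1.
\end{equation}

\section{Proof of main result}\label{sec:proof}

We normalise the two partition functions by setting
$$h_0(\Lambda)\coloneqq\log Z^0(\Lambda)-\tfrac\beta2|\partial\Lambda|,\qquad h_1(\Lambda)\coloneqq\log Z^1(\Lambda),\qquad f_i\coloneqq\sup_{\Lambda\neq\emptyset}\frac{h_i(\Lambda)}{|\Lambda|}.$$
Both $h_0$ and $h_1$ are invariant under automorphisms and vanish on the empty set.

\begin{lemma}\label{lem:super}
For every finite set $\Lambda$ and every $x\in\Lambda$,
\begin{align}
h_0(\Lambda)-h_0(\Lambda\setminus\{x\})&=\log q-t/2-\log\phi^0_\Lambda[x\text{ is isolated}],\label{eq:inc0}\\
h_1(\Lambda)-h_1(\Lambda\setminus\{x\})&=-\log\big(\tfrac1q+(1-\tfrac1q)\,\phi^1_\Lambda[x\in K_\Lambda]\big).\label{eq:inc1}
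\end{align}
These increments are non-decreasing in $\Lambda$ and at most $\log q+t$ in absolute value. Consequently, $f_i$ is finite and $h_i(A\cup A')+h_i(A\cap A')\geq h_i(A)+h_i(A')$ for all finite sets $A,A'$.
\end{lemma}
\begin{proof}
Let $d$ be the number of neighbours of $x$ in $\Lambda$. Then
$$\phi^0_\Lambda[x\text{ is isolated}]=qe^{-\beta d}\,\frac{Z^0(\Lambda\setminus\{x\})}{Z^0(\Lambda)}\qquad\text{and}\qquad|\partial\Lambda|-|\partial(\Lambda\setminus\{x\})|=D-2d,$$
which gives \eqref{eq:inc0}. The identity $k^1_{\Lambda\setminus\{x\}}=k^1_\Lambda-\one_{x\notin K_\Lambda}$ gives \eqref{eq:inc1}. By \ref{f:mono} and \ref{f:theta}, both probabilities are non-increasing in $\Lambda$, and the first is at least $e^{-t}$ by Harris' inequality. A set function with non-decreasing increments is supermodular.
\end{proof}

The main theorems will follow from the next two results. The first one controls ratios of partition functions.

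\begin{theorem}\label{thm:stable}
Let $i\in\{0,1\}$.
\begin{enumerate}[(i)]
\item For every $f<f_i$, there is an exhaustion $(\Lambda_n)$ such that
\begin{equation}\label{eq:stable}
h_i(\Lambda_n\setminus A)-h_i(\Lambda_n)\leq-f|A|\qquad\text{for all $n$ and all }A\subset\Lambda_n.
\end{equation}
\item If $(W_n)$ is a F\o lner sequence, then $h_i(W_n)/|W_n|\to f_i$, and $f_0=f_1$.
\end{enumerate}
\end{theorem}

The second one is a Peierls bound, and it needs some notation. Let $\xi$ be a Bernoulli percolation of parameter $p$ on $E$, independent of $\omega$. We write $\PP^i_\Lambda$ for the law of $(\omega,\xi)$ when $\omega$ has law $\phi^i_\Lambda$, and $\PP^1$ when $\omega$ has law $\phi^1_\beta$. The \emph{ordered set} $K$ is defined as $\mathcal C_o$ under $\PP^0_\Lambda$, as $K_\Lambda$ under $\PP^1_\Lambda$, and as $K_\infty$ under $\PP^1$. We superpose $\xi$ on $\omega$ away from $K$:
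$$\hat\omega\coloneqq\omega\cup\{e\in\xi:e\text{ has no endpoint in }K\}.$$
A set $A$ is \emph{sealed} if $\partial A\cap\hat\omega=\emptyset$, that is, if $A$ is a union of clusters of $\hat\omega$. Note that $K$ is sealed. Under $\PP^1_\Lambda$, every sealed subset of $\Lambda$ is disjoint from $K$. Under $\PP^0_\Lambda$, every sealed set containing $o$ contains $K$.

Given finite sets $X\subset U$, let $\bA_{X,U}$ be a sealed set $A$ with $X\subset A\subset U$ for which $|\partial A|$ is minimal, with ties broken by a fixed rule. If there is no such sealed set, $\bA_{X,U}$ is undefined.

\begin{theorem}\label{thm:peierls}
There is a universal constant $C_1$ such that the following holds for all $q\geq1$ and $t\geq2$, with $\kappa\coloneqq C_1\log(2t)/D$. For all finite sets $X\subset U\subset\Lambda$, there is a probability distribution $Q$ on $\{A:X\subset A\subset U\}$ such that, for every such $A$,
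\begin{equation}\label{eq:P1}
\PP^1_\Lambda[\bA_{X,U}=A]\leq Q(A)\,e^{-(\beta/2-\kappa)|\partial A|}\,e^{h_0(A)+h_1(\Lambda\setminus A)-h_1(\Lambda)}
\end{equation}
and, if $X=\{o\}$,
\begin{equation}\label{eq:P0}
\PP^0_\Lambda[\bA_{X,U}=A]\leq q\,Q(A)\,e^{-(\beta/2-\kappa)|\partial A|}\,e^{h_1(A)+h_0(\Lambda\setminus A)-h_0(\Lambda)}.
\end{equation}
\end{theorem}

We postpone the proofs of these two theorems and first derive the main results. To know that Theorem~\ref{thm:peierls} is useful near $\beta_c$, we need a lower bound on $D\beta_c$ that does not depend on $D$.

\begin{lemma}\label{lem:lower}
If $\theta(\beta)>0$, then $t\geq\frac12\log q$.
\end{lemma}
\begin{proof}
Let $\gamma$ be a self-avoiding path with $n$ edges and vertex set $S\subset\Lambda$. If $\gamma$ is open, then $k^1_\Lambda\leq k^1_{\Lambda\setminus S}+1$, and $k^1_{\Lambda\setminus S}$ does not depend on the edges of $\gamma$. By Lemma~\ref{lem:super}, every increment of $h_1$ is at least $h_1(\{o\})=\log(1+(q-1)e^{-t})\geq\log q-t$. Hence
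$$\phi^1_\Lambda[\gamma\text{ is open}]\leq p^nq\,\frac{Z^1(\Lambda\setminus S)}{Z^1(\Lambda)}\leq\beta^nq\,(e^t/q)^{n+1}.$$
Letting $\Lambda\uparrow V$ and summing over the at most $D^n$ paths from $o$, we get $\theta(\beta)\leq e^t(te^t/q)^n$ for all $n$. So $\theta(\beta)>0$ forces $q\leq te^t\leq e^{2t}$.
\end{proof}

Fix a universal constant $t_0\geq2$ such that $C_1\log(2t)\leq t/8$ for all $t\geq t_0$. Thus
\begin{equation}\label{eq:kappa}
\beta/2-\kappa\geq3\beta/8\qquad\text{whenever }t\geq t_0.
\end{equation}
We fix any $q_0>e^{2t_0}$, set $c\coloneqq c_1/8$, and assume that $q\geq q_0$.

\begin{proof}[Proof of Theorem~\ref{thm:amenable}]
Write $f_*\coloneqq f_0=f_1$. In Steps 1--3 we fix $\beta$ with $t\geq t_0$. For $M\geq1$, let $R_M$ be the set of vertices outside $K$ whose $\hat\omega$-cluster has at least $M$ vertices, and let $R_\infty\coloneqq\bigcap_MR_M$. The event $\{x\in R_M\}$ depends locally on $(\omega,K,\xi)$, so Lemma~\ref{lem:local} applies to it.

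\smallskip
\emph{Step 1: finite holes in the ordered set are rare.} Fix $M\geq1$ and $\varepsilon>0$, and let $U=B(o,M)$. Let $\Lambda\supset U$ belong to the exhaustion of Theorem~\ref{thm:stable} for $i=1$ and $f=f_*-\varepsilon$. If $o\notin K\cup R_M$, then the $\hat\omega$-cluster of $o$ is a sealed subset of $U$, so $\bA_{\{o\},U}$ is defined. For $A\subset U$, we have
$$h_0(A)+h_1(\Lambda\setminus A)-h_1(\Lambda)\leq f_*|A|-(f_*-\varepsilon)|A|\leq\varepsilon|U|.$$
Summing \eqref{eq:P1} over $A$ and using $|\partial A|\geq D$, we obtain $\PP^1_\Lambda[o\notin K\cup R_M]\leq e^{\varepsilon|U|}e^{-(\beta/2-\kappa)D}$. We let $\Lambda\uparrow V$, then $\varepsilon\to0$, then $M\to\infty$, and find that
\begin{equation}\label{eq:holes}
\PP^1[o\notin K\cup R_\infty]\leq(2t)^{C_1}e^{-t/2}.
\end{equation}

\emph{Step 2: there is no infinite interface.} We claim that $K$ and $R_\infty$ are $\PP^1$-almost surely not both non-empty. Otherwise, by invariance, there is $r$ such that
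$$a\coloneqq\PP^1[o\in K,\ B(o,r)\cap R_\infty\neq\emptyset]>0.$$
Fix $M$, let $(W_n)$ be a F\o lner sequence, and work under $\PP^1_\Lambda$ with $\Lambda=W_n$. Let $\mathbf X$ consist of the first vertex, in a fixed order, of each $\hat\omega$-cluster in $R_M$. Then $|\mathbf X|\leq|\Lambda|/M$. Since $\Lambda\setminus K$ is sealed, the set $\bA\coloneqq\bA_{\mathbf X,\Lambda}$ is defined. It contains $R_M$ and is disjoint from $K$.

There are at most $(eM)^{|\Lambda|/M}$ possible values $X$ of $\mathbf X$, and $h_0(A)+h_1(\Lambda\setminus A)\leq f_*|\Lambda|$ for all $A\subset\Lambda$. By \eqref{eq:P1} and \eqref{eq:kappa},
$$\EE^1_\Lambda\big[e^{\beta|\partial\bA|/4}\big]\leq\sum_X\sum_Ae^{\beta|\partial A|/4}\,\PP^1_\Lambda[\bA_{X,\Lambda}=A]\leq(eM)^{|\Lambda|/M}e^{f_*|\Lambda|-h_1(\Lambda)}.$$
Jensen's inequality and Theorem~\ref{thm:stable}(ii) now give
\begin{equation}\label{eq:interface}
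\limsup_{n\to\infty}\frac{\EE^1_{W_n}|\partial\bA|}{|W_n|}\leq\frac{4\log(eM)}{\beta M}.
\end{equation}
On the other hand, if $x\in K$ and $B(x,r)$ meets $R_M$, then $B(x,r)$ contains an edge of $\partial\bA$. By Lemma~\ref{lem:local} and transitivity, this event has probability at least $a/2$ as soon as $x$ is far enough from $V\setminus\Lambda$. Each edge lies in at most $|B(o,r)|$ balls of radius $r$. Hence the left-hand side of \eqref{eq:interface} is at least $a/(2|B(o,r)|)$, which is a contradiction for large $M$. This proves the claim.

If $\theta(\beta)>0$, then $K\neq\emptyset$ almost surely by \ref{f:tail}, and so $R_\infty=\emptyset$. Together with \eqref{eq:holes}, this shows that
\begin{equation}\label{eq:gap}
\theta(\beta)=0\qquad\text{or}\qquad\theta(\beta)\geq1-(2t)^{C_1}e^{-t/2}\geq1-e^{-3t/8}.
\end{equation}

\emph{Step 3: large finite clusters of the free measure are rare.} Fix a finite set $U\ni o$ and $\varepsilon>0$. Let $\Lambda\supset U$ belong to the exhaustion of Theorem~\ref{thm:stable} for $i=0$ and $f=f_*-\varepsilon$. If $\mathcal C_o\subset U$ and $|\mathcal C_o|\geq N$, then $\bA_{\{o\},U}$ is defined and has at least $N$ vertices. By \eqref{eq:P0}, this has probability at most $qe^{\varepsilon|U|}e^{-(\beta/2-\kappa)\psi(N)}$. Letting $\Lambda\uparrow V$, then $\varepsilon\to0$, then $U\uparrow V$, we obtain
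\begin{equation}\label{eq:free}
\phi^0_\beta[N\leq|\mathcal C_o|<\infty]\leq q\,e^{-(\beta/2-\kappa)\psi(N)}.
\end{equation}

\emph{Step 4: conclusion.} Let $t_c\coloneqq D\beta_c$. By Lemma~\ref{lem:lower}, $t_c\geq\frac12\log q>t_0$. For $t_0\leq t<t_c$, all clusters of $\phi^0_\beta$ are finite. So \eqref{eq:free} with $N=1$ gives $1\leq q(2t)^{C_1}e^{-t/2}\leq qe^{-3t/8}$. Therefore $t_c\leq\frac83\log q$, and then
$$t_c\leq2\log q+2C_1\log(2t_c)\leq2\log q+C\log\log q.$$
The function $\beta\mapsto\phi^0_\beta[|\mathcal C_o|\geq N]=\sup_\Lambda\phi^0_\Lambda[|\mathcal C_o|\geq N]$ is lower semicontinuous. Letting $\beta\uparrow\beta_c$ in \eqref{eq:free} and using \eqref{eq:psi}, we get
$$\phi^0_{\beta_c}[|\mathcal C_o|\geq N]\leq qe^{-\beta_c\psi(N)/4}\leq q^{1-c\sqrt{N/D}}.$$
Letting $\beta\downarrow\beta_c$ in \eqref{eq:gap} and using right-continuity, we get
\begin{equation}\label{eq:jump}
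1-\theta(\beta_c)\leq(2t_c)^{C_1}e^{-t_c/2}\leq e^{-3t_c/8}\leq\min\{q^{-1/8},1/2\}.
\end{equation}
This proves \eqref{eq:main} at $\beta_c$.

Finally, \eqref{eq:inc1} shows that $\theta(\beta)\leq e^{h_1(\Lambda\setminus\{o\})-h_1(\Lambda)}$ for every $\Lambda\ni o$. By \eqref{eq:stable}, it follows that $\theta(\beta)\leq e^{-f_*}\leq e^{-h_0(\{o\})}=e^{t/2}/q$. Since $\theta(\beta_c)\geq1/2$, we deduce that $t_c\geq2\log q-2$. Inserting both bounds on $t_c$ in \eqref{eq:jump} gives $1-\theta(\beta_c)\leq(\log q)^C/q$ for a universal $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:amenable}, we may assume that $G$ is nonamenable. Choose $\iota>0$ such that $|\partial A|\geq\iota|A|$ for all finite $A$. The derivative of $\log Z^i(\Lambda)$ in $\beta$ is a sum of at most $D|\Lambda|$ terms $\phi^i_\Lambda[e\in\omega]/p-1$, each of which lies in $[-1,0]$ by \eqref{eq:harris}. Hence $f_0$ and $f_1$ are Lipschitz functions of $\beta$. The sets
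$$I_1\coloneqq\{\beta\geq t_0/D:f_1>f_0-\beta\iota/8\},\qquad I_0\coloneqq\{\beta\geq t_0/D:f_0>f_1-\beta\iota/8\}$$
are thus relatively open in $[t_0/D,\infty)$, and they cover this interval.

Let $\beta\in I_1$, and let $\Lambda\ni o$ belong to the exhaustion of Theorem~\ref{thm:stable} for $i=1$ and $f=f_0-\beta\iota/8$. For every $A\subset\Lambda$,
$$h_0(A)+h_1(\Lambda\setminus A)-h_1(\Lambda)\leq\beta\iota|A|/8\leq\beta|\partial A|/8.$$
If $o\notin K$, then $\bA_{\{o\},\Lambda}$ is defined, because $\Lambda\setminus K$ is sealed. By \eqref{eq:P1} and \eqref{eq:kappa}, this has probability at most $e^{-t/4}$. Therefore
\begin{equation}\label{eq:I1}
\theta(\beta)\geq1-e^{-t/4}\qquad\text{for }\beta\in I_1.
\end{equation}
Now let $\beta\in I_0$, and use the exhaustion for $i=0$ and $f=f_1-\beta\iota/8$. Under $\PP^0_\Lambda$, the set $\bA_{\{o\},\Lambda}$ is always defined and contains $\mathcal C_o$. The same computation with \eqref{eq:P0} yields
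\begin{equation}\label{eq:I0}
\phi^0_\beta[|\mathcal C_o|\geq N]\leq qe^{-\beta\psi(N)/4}\qquad\text{for $\beta\in I_0$ and }N\geq1.
\end{equation}

By \eqref{eq:I1} and Lemma~\ref{lem:lower}, we have $t\geq\frac12\log q>t_0$ on $I_1$. By \eqref{eq:I0} with $N=1$, we have $t\leq4\log q$ on $I_0$. So neither set is the whole interval, and both are non-empty. By connectedness, they intersect. For $\beta\in I_0\cap I_1$, the bounds \eqref{eq:I1} and \eqref{eq:I0} imply \eqref{eq:main}, since $t\geq\frac12\log q$.
\end{proof}

We now turn to the two postponed theorems. The first uses only supermodularity and transitivity, through a standard property of maximisers of supermodular functions.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Fix $f<f_i$ and let $H(A)\coloneqq h_i(A)-f|A|$, which is supermodular. For a finite set $W$, the maximisers of $H$ among the subsets of $W$ are closed under unions. Let $W^*$ be the largest one. For every $A\subset W^*$ we have $H(W^*\setminus A)\leq H(W^*)$, which is the inequality in \eqref{eq:stable}.

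The map $W\mapsto W^*$ is monotone. Indeed, if $U\subset W$, then
$$H(U^*\cup W^*)\geq H(W^*)+H(U^*)-H(U^*\cap W^*)\geq H(W^*),$$
so $U^*\subset W^*$. Since $f<f_i$, there is a finite set $U$ with $H(U)>0$, and then $U^*\neq\emptyset$. Pick $y\in U^*$ and $r$ such that $U\subset B(y,r)$. Moving $U$ by an automorphism that sends $y$ to $x$, we see that
\begin{equation}\label{eq:deep}
B(x,r)\subset W\quad\Longrightarrow\quad x\in W^*.
\end{equation}
Hence $\Lambda_n\coloneqq B(o,n)^*$ is an exhaustion, and (i) follows.

For a F\o lner sequence, \eqref{eq:deep} gives $|W_n\setminus W_n^*|=o(|W_n|)$. Since $H(W_n^*)\geq H(\emptyset)=0$ and $H$ has bounded increments, we get $h_i(W_n)\geq f|W_n|-o(|W_n|)$. As $f<f_i$ was arbitrary, $h_i(W_n)/|W_n|\to f_i$. Finally, $0\leq k^0_W-k^1_W\leq|\partial W|$ implies $|h_0(W)-h_1(W)|\leq(\beta/2+\log q)|\partial W|$, so $f_0=f_1$.
\end{proof}

For Theorem~\ref{thm:peierls} we need an energy estimate and an entropy estimate. In the energy estimate, the role of $\xi$ is to charge those edges of $\partial A$ that do not touch the ordered set.

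\begin{lemma}\label{lem:energy}
Let $A\subset\Lambda$, and let $T$ be a set of edges that have an endpoint in $\Lambda$ and do not belong to $\partial A$. Then
$$\PP^1_\Lambda[A\text{ is sealed},\ T\subset\omega\cup\xi]\leq(2p)^{|T|}\,w_1(A),\qquad w_1(A)\coloneqq e^{-\beta|\partial A|/2}e^{h_0(A)+h_1(\Lambda\setminus A)-h_1(\Lambda)}.$$
If $o\in A$, then
$$\PP^0_\Lambda[A\text{ is sealed},\ T\subset\omega\cup\xi]\leq(2p)^{|T|}\,w_0(A),\qquad w_0(A)\coloneqq qe^{-\beta|\partial A|/2}e^{h_1(A)+h_0(\Lambda\setminus A)-h_0(\Lambda)}.$$
\end{lemma}
\begin{proof}
We sum over the $2^{|T|}$ ways of assigning each edge of $T$ to $\omega$ or to $\xi$. Whether $A$ is sealed depends on $\xi$ only through $\partial A$, so each edge assigned to $\xi$ contributes a factor $p$. It therefore suffices to prove that $\PP^i_\Lambda[A\text{ is sealed},\,T\subset\omega]\leq p^{|T|}w_i(A)$. Write $A'\coloneqq\Lambda\setminus A$, $T_1\coloneqq T\cap E(A)$ and $T_2\coloneqq T\setminus T_1$. We will use that $qe^{-\beta m}\leq1+(q-1)e^{-\beta m}$ for all $m\geq0$.

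Consider the wired case. Let $\mathcal F$ be the family of clusters of $\omega\setminus\partial A$ that are contained in $A'$. For $F\in\mathcal F$, let $m(F)$ be the number of edges between $F$ and $A$. The set $A$ is sealed if and only if $\partial A$ is closed in $\omega$ and these $\sum_Fm(F)$ edges are closed in $\xi$. In that case $k^1_\Lambda=k^0_A+|\mathcal F|$. Hence
$$Z^1(\Lambda)\,\PP^1_\Lambda[A\text{ is sealed},\,T\subset\omega]=e^{-\beta|\partial A|}\;\Ep\big[q^{k^0_A}\one_{T_1\subset\omega}\big]\;\Ep\Big[\one_{T_2\subset\omega}\prod_{F\in\mathcal F}qe^{-\beta m(F)}\Big].$$
Now $k^1_{A'}$ counts the $F\in\mathcal F$ all of whose edges to $A$ are closed. Thus
$$\prod_{F\in\mathcal F}qe^{-\beta m(F)}\leq\prod_{F\in\mathcal F}\big(1+(q-1)e^{-\beta m(F)}\big)=\Ep\big[q^{k^1_{A'}}\,\big|\,\omega\setminus\partial A\big].$$
By \eqref{eq:harris}, the probability is at most $p^{|T|}e^{-\beta|\partial A|}Z^0(A)Z^1(A')/Z^1(\Lambda)=p^{|T|}w_1(A)$.

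In the free case, we may assume that $T\subset E(\Lambda)$. Let $n_1\coloneqq|\partial A\cap E(\Lambda)|$ and $n_2\coloneqq|\partial A|-n_1$. Let $\mathcal F$ now be the family of clusters of the restriction of $\omega$ to $A$, let $F_o$ be the one containing $o$, and let $m(F)$ be the number of edges of $\partial A$ with an endpoint in $F$. The set $A$ is sealed if and only if $\partial A$ is closed in $\omega$ and the edges of $\partial A$ that do not touch $F_o$ are closed in $\xi$. Hence
$$Z^0(\Lambda)\,\PP^0_\Lambda[A\text{ is sealed},\,T\subset\omega]=e^{-\beta n_1}\;\Ep\Big[q\,\one_{T_1\subset\omega}\prod_{F\neq F_o}qe^{-\beta m(F)}\Big]\;\Ep\big[q^{k^0_{A'}}\one_{T_2\subset\omega}\big].$$
As before, the product is at most $\Ep[q^{k^1_A}\mid\omega\setminus\partial A]$. By \eqref{eq:harris}, the probability is at most $p^{|T|}qe^{-\beta n_1}Z^1(A)Z^0(A')/Z^0(\Lambda)$. This equals $p^{|T|}w_0(A)$, because $|\partial A'|-|\partial\Lambda|=n_1-n_2$.
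\end{proof}

For the entropy estimate, we fix finite sets $X\subset U$ and define a contraction procedure. It acts on partitions of $V$ into \emph{blocks}, starting from the singletons of $U$ and the block $V\setminus U$. A block is \emph{active} if it is contained in $U\setminus X$. At step $j$, we select an active block $S_j$ of least cardinality, breaking ties by a fixed rule. We then choose an edge $e_j\in\partial S_j$ and merge $S_j$ with the block containing the other endpoint of $e_j$. After $|U\setminus X|$ steps, no active block remains.

The sequence $\mathbf e=(e_j)$ is called a \emph{run}. It determines the blocks $S_j$, and its edges are distinct. Its \emph{output} is the union of the final blocks that meet $X$. Two inactive blocks never merge, so the output contains $X$ and is contained in $U$. If each $e_j$ is chosen uniformly, the run $\mathbf e$ has probability
$$Q(\mathbf e)=\prod_j\frac1{b_j},\qquad\text{where }b_j\coloneqq|\partial S_j|.$$
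We write $Q(A)$ for the probability that the output is $A$.

The next lemma bounds the sum over scales. It is the only place where Theorem~\ref{thm:isop} affects the value of $q_0$.

\begin{lemma}\label{lem:entropy}
There is a universal constant $C_1$ such that, for $t\geq2$, every run and every finite set $A$,
$$\sum_j\frac{2m_j\log(2\beta b_j)}{b_j}\leq\frac{C_1\log(2t)}{D}\,|\partial A|,\qquad\text{where }m_j\coloneqq|\partial S_j\cap\partial A|.$$
\end{lemma}
\begin{proof}
Let $u_j\coloneqq b_j/D$, which is at least $1$ by Lemma~\ref{lem:small}. Since $\log(2t)\geq1$,
$$\log(2\beta b_j)=\log(2t)+\log u_j\leq2\sqrt{u_j}\,\log(2t).$$
Each edge of $\partial S_j$ has an endpoint in $S_j$. So the sum in the statement is at most
$$\frac{4\log(2t)}{D}\sum_jm_ju_j^{-1/2}\leq\frac{8\log(2t)}{D}\,|\partial A|\,\max_{y\in V}\sum_{j:\,y\in S_j}u_j^{-1/2}.$$
Fix $y$. When a block containing $y$ is selected, it either becomes inactive or merges with an active block that is at least as large. Hence the sizes of the successive selected blocks containing $y$ at least double each time. By Lemma~\ref{lem:small} and Theorem~\ref{thm:isop}, we have $u_j\geq|S_j|/2$ if $|S_j|\leq D/2$, and $u_j\geq c_1\sqrt{|S_j|/D}$ otherwise. Therefore
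$$\sum_{j:\,y\in S_j}u_j^{-1/2}\leq\sum_{k\geq0}2^{-(k-1)/2}+c_1^{-1/2}\sum_{k\geq0}2^{-(k-1)/4},$$
which is a universal constant.
\end{proof}

It remains to combine the two estimates.

\begin{proof}[Proof of Theorem~\ref{thm:peierls}]
Fix $i\in\{0,1\}$ and $X\subset A\subset U$, with $X=\{o\}$ if $i=0$. Call a set $S\subset U\setminus X$ \emph{heavy} if $|\partial S\cap\partial A|>|\partial S|/2$, and \emph{light} otherwise.

We claim that, on the event $\{\bA_{X,U}=A\}$, every heavy set $S$ has an edge in $\partial S\setminus\partial A$ that is open in $\hat\omega$. Suppose not, and consider the symmetric difference $A\triangle S$. It contains $X$, is contained in $U$, and has boundary $\partial A\triangle\partial S$. So it is sealed, and its boundary has $|\partial A|+|\partial S|-2|\partial S\cap\partial A|<|\partial A|$ edges. This contradicts the minimality of $A$.

On the event $\{\bA_{X,U}=A\}$, we can therefore generate a \emph{guided} run as follows. If $S_j$ is light, we choose $e_j$ uniformly in $\partial S_j\setminus\partial A$, using independent randomness. If $S_j$ is heavy, we let $e_j$ be the first edge of $\partial S_j\setminus\partial A$, in a fixed order, that is open in $\hat\omega$. No edge of $\partial A$ is ever chosen, so every block stays inside $A$ or inside $V\setminus A$. Every final block either meets $X$ or contains $V\setminus U$. Hence the output of the guided run is $A$.

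Fix a run $\mathbf e$ that avoids $\partial A$, and let $T$ be the set of its edges $e_j$ for which $S_j$ is heavy. If $\bA_{X,U}=A$ and the guided run equals $\mathbf e$, then $A$ is sealed and $T\subset\omega\cup\xi$. By Lemma~\ref{lem:energy} and $p\leq\beta$, this happens with probability at most
$$w_i(A)\prod_{j:\,S_j\text{ heavy}}2\beta\prod_{j:\,S_j\text{ light}}\frac1{b_j-m_j}.$$
We compare each factor with $1/b_j$. Note that $\log(2\beta b_j)\geq\log(2t)\geq1$. For a heavy block we have $2m_j/b_j\geq1$, and for a light block we have $b_j/(b_j-m_j)\leq e^{2m_j/b_j}$. In both cases, the factor is at most
$$\frac1{b_j}\exp\Big(\frac{2m_j\log(2\beta b_j)}{b_j}\Big).$$
By Lemma~\ref{lem:entropy}, the probability above is thus at most $w_i(A)e^{\kappa|\partial A|}Q(\mathbf e)$. Summing over the runs that avoid $\partial A$ and have output $A$, we conclude that
$$\PP^i_\Lambda[\bA_{X,U}=A]\leq w_i(A)\,e^{\kappa|\partial A|}\,Q(A).$$
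This is \eqref{eq:P1} for $i=1$ and \eqref{eq:P0} for $i=0$.
\end{proof}

\end{document}
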